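\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\textbf{Sharp higher integrability\\ for small linear dilatation in space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

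\begin{abstract}
For all $K>1$ sufficiently close to $1$, a quasiregular map in $\R^3$ with linear dilatation at most $K$ belongs to $W^{1,p}_{\mathrm{loc}}$ for every $p<3K/(K-1)$, and this exponent is optimal. We deduce this from a theorem in every dimension for the Ahlfors dilatation, which is dominated by both the inner and the outer dilatation.
\end{abstract}

\begingroup
\renewcommand{\abstractname}{AI disclosure}
\begin{abstract}
This paper and its proofs were produced by an AI system. The ideas it takes from earlier work are identified at the end of the Introduction.
\end{abstract}
\endgroup

\section{Introduction}

Astala \cite{Astala} proved that planar $K$-quasiconformal maps lie in $W^{1,p}_{\mathrm{loc}}$ for $p<2K/(K-1)$. In dimension $n\geq3$ the corresponding problem depends on how distortion is measured. If $A\in\R^{n\times n}$ has positive determinant and singular values $\lambda_1\geq\dots\geq\lambda_n$, its outer, inner and linear dilatations are
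\[
K_O(A)=\frac{\lambda_1^n}{\det A},\qquad K_I(A)=\frac{\det A}{\lambda_n^n},\qquad H(A)=\frac{\lambda_1}{\lambda_n}.
\]
The recent computation of the norm of the Beurling--Ahlfors transform \cite{AAB} has led to the sharp exponent $nK/(K-1)$ under the hypothesis $K_O\leq K$ \cite{HBL}. The hypothesis $H\leq K$ is weaker. It is the one in the metric definition of quasiconformality, and the one under which Iwaniec and Martin \cite{IM93} posed their conjectures on critical exponents. The purpose of this paper is to find the exact exponent under this hypothesis when $n=3$ and $K$ is close to $1$.

We work in all dimensions $n\geq 3$, with a fourth dilatation $\cK(A)\geq1$, defined by
\begin{equation}\label{eq:K}
\log^2\cK(A)=\frac{n}{n-1}\sum_{i=1}^n\log^2\frac{\lambda_i}{(\det A)^{1/n}}.
\end{equation}
Up to normalization, $\log\cK$ is the Riemannian distance between conformal structures considered by Ahlfors \cite{Ahlfors}. We have $\cK(A^{-1})=\cK(A)$ and
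\begin{equation}\label{eq:compare}
\cK\leq\min\{K_O,K_I\}\quad\text{for all }n,\qquad\qquad \cK\leq H\quad\text{for }n=3.
\end{equation}
To see this, note that $\log\cK$ is a convex function of the numbers $\log(\lambda_1/\lambda_i)$. It is therefore enough to test the extreme configurations, which up to scaling are $(1,\dots,1,1/K)$ and $(K,1,\dots,1)$, and for these $\cK=K$. Let $|\cdot|$ be the Euclidean norm of a matrix and put
\[
\cC_K=\{0\}\cup\{A:\det A>0,\ \cK(A)\leq K\}.
\]

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $Q=\R^n/\Z^n$. There is $p_n>n$ such that, if $p\geq p_n$ and $1\leq K<p/(p-n)$, then
\[
\int_Q|\D\varphi|^p\dd x\leq C\int_Q\dist^p(\D\varphi,\cC_K)\dd x\qquad\text{for all }\varphi\in C^\infty_{\mathrm{per}}(Q;\R^n).
\]
The constant $C=C(n,p,K)$ is locally bounded in this range of $(p,K)$.
\end{theorem}

For $K>1$, the condition $K<p/(p-n)$ is the same as $p<nK/(K-1)$. A standard localization gives the following consequence, in which $\dim$ is Hausdorff dimension.

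\begin{corollary}\label{cor:main}
For each $n\geq3$ there is $K_n>1$ with the following property. Let $1<K\leq K_n$, let $\Omega\subset\R^n$ be a domain, and let $f\in W^{1,n}_{\mathrm{loc}}(\Omega;\R^n)$ satisfy $\D f\in\cC_K$ a.e. Then
\begin{equation}\label{eq:exponent}
f\in W^{1,p}_{\mathrm{loc}}(\Omega;\R^n)\qquad\text{for all }p<\frac{nK}{K-1}.
\end{equation}
If $f$ is also a homeomorphism, then every $E\subset\Omega$ with $\dim E>0$ satisfies
\begin{equation}\label{eq:dimension}
\frac1K\Bigl(\frac1{\dim E}-\frac1n\Bigr)\leq\frac1{\dim f(E)}-\frac1n\leq K\Bigl(\frac1{\dim E}-\frac1n\Bigr).
\end{equation}
In particular, for $n=3$ these conclusions hold for quasiregular maps with linear dilatation at most $K$.
\end{corollary}

The radial stretching $|x|^{1/K-1}x$ has $\cK=H=K$, and its derivative is not locally integrable to the power $nK/(K-1)$. Thus \eqref{eq:exponent} is optimal.

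That quasiconformal maps have some higher integrability is Gehring's theorem \cite{Gehring}. Reshetnyak \cite{Reshetnyak} showed that the exponent tends to infinity as the dilatation tends to $1$. The closest earlier result is the theorem of Huang, Bian and Li \cite{HBL} for $K_O$, which holds for every $K$ and includes a weak-type endpoint; an even-dimensional theory had been announced in \cite{AAB}. In $\R^3$ the bound $H\leq K$ only yields $K_O\leq K^2$. So \cite{HBL} gives the exponent $3K^2/(K^2-1)$, which as $K\to1$ is half of the correct one. By \eqref{eq:compare}, for $K\leq K_n$ Corollary~\ref{cor:main} also recovers the exponent for $K_O$ from a weaker hypothesis.

We do not remove the restriction $K\leq K_n$, and for $n\geq4$ we do not obtain the sharp exponent for $H$. Nor do we settle Gehring's conjecture, which for $n=3$ predicts the exponent $3/(1-K^{-1/2})$ when $\max\{K_O,K_I\}\leq K$. That hypothesis implies $\cK\leq K^{1/\sqrt3}$, so for $K$ near $1$ Corollary~\ref{cor:main} gives $3/(1-K^{-1/\sqrt3})$, compared with $3/(1-K^{-1})$ from \cite{HBL}.

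Truncation of a gradient by $L^2$-projection, and the sign inequality it produces, come from \cite{AAB}. Integration over the truncation level goes back to \cite{BMS}. From \cite{HBL} we take the vectorial projection lemma, the idea of coupling different levels in order to cancel a first variation, and the three-dimensional case of the polynomial $m_t$ below. What is new is the choice of functional. We pair truncated gradients with the cofactors of other truncations, and then subtract a small multiple of $m_t$. Near the conformal matrices the quadratic terms are exactly critical on the whole boundary of $\cC_K$, and for the pairing alone the cubic terms are critical too. The subtraction gives the cubic terms a favourable sign while preserving equality for radial stretchings.

\section{Proof}

Write $X:X'=\tr(X^TX')$. Given $A\in\R^{n\times n}$, put $J=\det A$ and $Y=\cof A$, so that $A:Y=nJ$. A measurable family of matrices $(W_t)_{t>0}$ is \emph{admissible} for $A$ if $W_t=A$ for all large $t$ and, for a.e.\ $t$,
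\[
|W_t|\leq\sqrt n\,t,\quad\text{with equality whenever }W_t\neq A.
\]
We call $t$ \emph{active} if $W_t\neq A$. Let $p\geq2n$ and $0<\eta\leq\frac14$, and set
\[
a=\frac{n-2}{p-2},\qquad b=\frac{n-2}{p-1}.
\]
For a matrix $W$ we abbreviate $U=A-W$ and $V=Y-\cof W$, and we define
\begin{align*}
m_t(W)&=A:V-(n-2)(J-\det W)-t^{n-2}\,W:U,\\
\ell_t(W)&=U:(Y-t^{n-2}W)+aA:V-(n-1)b\,(J-\det W)-\eta\, m_t(W).
\end{align*}
For an admissible family let
\begin{align*}
\cB(U,V)&=(n-2)\iint_{0<t<s}t^{p-3}s^{1-n}\,U_t:V_s\dd s\dd t,\\
\cI(A,W)&=\int_0^\infty t^{p-n-1}\ell_t(W_t)\dd t-\cB(U,V).
\end{align*}
These integrals converge absolutely. Replacing $(A,W_t)$ by $(\tau A,\tau W_{t/\tau})$ multiplies $\cI$ by $\tau^p$. Replacing it by $(RAR',RW_tR')$, with $R,R'\in\mathrm{SO}(n)$, leaves $\cI$ unchanged.

\begin{lemma}\label{lem:pointwise}
There are $\eta$, $p_n$ and $C$, depending only on $n$, such that the following hold whenever $p\geq p_n$ and $W$ is admissible for $A$.
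\begin{enumerate}
\item[\textup{(i)}] If $\det A>0$ and $\cK(A)\leq p/(p-n)$, then
\[
\cI(A,W)\geq\frac1{p^2}\Bigl(\frac1{\cK(A)}-\frac{p-n}{p}\Bigr)\Bigl(\frac{|A|}{\sqrt n}\Bigr)^p.
\]
\item[\textup{(ii)}] For every $A$ we have $\cI(A,W)\geq-C^p|A|^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $c,C>0$ and the constants in $O(\cdot)$ depend only on $n$, and not on $\eta$ or $p$. We take $\eta$ small first and then $p_n$ large.

To estimate $\cB$ we use the quadratic form
\[
\cQ(g)=\iint_{0<t<s}t^{p-2}g_tg_s\dd s\dd t=\frac{p-2}2\int_0^\infty t^{p-3}\Bigl(\int_t^\infty g_s\dd s\Bigr)^2\dd t,\qquad g\geq0.
\]
The second expression shows that $\cQ(g+g')\leq2\cQ(g)+2\cQ(g')$ and, by Hardy's inequality, that
\begin{equation}\label{eq:hardy}
\cQ(g)\leq\frac2{p-2}\int_0^\infty t^{p-1}g_t^2\dd t.
\end{equation}
For any two families of matrices $u,v$,
\begin{equation}\label{eq:BQ}
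|u_t|\leq Ct\,g_t,\quad|v_t|\leq Ct^{n-1}g_t\qquad\Longrightarrow\qquad|\cB(u,v)|\leq C\cQ(g).
\end{equation}
Steps 1--5 prove (i), and Step 6 proves (ii).

\medskip\noindent\textbf{Step 1: normalization.}
We may assume that $A=\diag(\lambda_i)$. Let $\bar\lambda$ be the mean of the $\lambda_i$, and scale so that $\bar\lambda+|A-\bar\lambda I|/\sqrt{n(n-1)}=1$. Write $A=I+\mu$, with $\mu=\diag(\mu_i)$, and let $\sigma_k$ be the elementary symmetric polynomials. The normalization says that
\[
\rho:=|\mu|=-\sigma_1(\mu),\qquad\text{hence}\qquad\sigma_2(\mu)=0.
\]
Since $\log\cK(A)\leq C/p$, we have $\rho\leq C/p$. Also $|A|^2=n-2\rho+\rho^2\leq n$.

Put $\delta=\sigma_3(\mu)$. Newton's identity gives
\begin{equation}\label{eq:delta}
3\delta=\sum_i\mu_i^2(\mu_i+\rho),
\end{equation}
and every summand is nonnegative. Thus $0\leq\delta\leq\rho^3$. We read $\delta/\rho$ as $0$ when $\rho=0$. Moreover
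\[
\sum_{i\neq j}\mu_i^2\mu_j^2=\sum_i\mu_i^2(\rho^2-\mu_i^2)\leq6\rho\delta,
\]
so $\sigma_k(\mu)=O(\rho\delta)$ for $k\geq4$. With $S=\tr A$ and $T=\tr Y$, it follows that
\begin{gather}
S=n-\rho,\qquad J=1-\rho+\delta+O(\rho\delta),\qquad T=n-(n-1)\rho+(n-3)\delta+O(\rho\delta),\label{eq:SJT}\\
Y=(1-\rho)I-\mu+P,\qquad|P|^2\leq C\rho\delta.\label{eq:Y}
\end{gather}

Next we compare $\rho$ with $\kappa=1-1/\cK(A)$. Let $F$ be smooth near $0$, with $F(0)=0$. Hermite interpolation at the nodes $0,0,-\rho$ gives numbers $\alpha_1,\alpha_2$ such that
\[
F(x)=\alpha_1x+\alpha_2x^2+\bigl(\tfrac16F'''(0)+O(\rho)\bigr)x^2(x+\rho)\qquad\text{for }|x|\leq\rho.
\]
Summing over $x=\mu_i$ and using \eqref{eq:delta}, we get
\[
\sum_iF(\mu_i)=F(-\rho)+\tfrac12F'''(0)\,\delta+O(\rho\delta).
\]
We apply this to $\log(1+x)$ and to $\log^2(1+x)$, whose third derivative at $0$ is $-6$. Then \eqref{eq:K} becomes
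\[
\log^2(1-\kappa)=\log^2(1-\rho)-\frac{3n}{n-1}\,\delta+O(\rho\delta).
\]
Since $\delta\leq\rho^3$, this implies
\begin{equation}\label{eq:kappa}
\rho-\kappa=\bigl(3+O(1/p)\bigr)\frac{n}{2(n-1)}\,\frac\delta\rho.
\end{equation}

\medskip\noindent\textbf{Step 2: a reference family.}
Let $W_t^0=tI$ for $t<1$ and $W^0_t=A$ for $t\geq1$. Let $U^0,V^0$ be the corresponding differences, and put $u=U-U^0$ and $v=V-V^0$. By Fubini's theorem,
\[
\cB(u,V^0)+\cB(U^0,v)=\int_0^\infty t^{p-n-1}\bigl(u_t:Z_t+Z_t^*:v_t\bigr)\dd t,
\]
where
\begin{align*}
Z_t&=(1-t^{n-2})Y-(n-2)t^{n-2}(1-t)I,&Z_t^*&=aA-btI&&\text{for }t<1,\\
Z_t&=0,&Z_t^*&=t^{2-p}(aA-bI)&&\text{for }t\geq1.
\end{align*}
Set $\Lambda_t(W)=\ell_t(W)-U:Z_t-Z_t^*:V$ and $e_t=\Lambda_t(W_t)-\Lambda_t(W_t^0)$. Since $\cB$ is bilinear,
\begin{equation}\label{eq:expand}
\cI(A,W)-\cI(A,W^0)=\int_0^\infty t^{p-n-1}e_t\dd t-\cB(u,v).
\end{equation}
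Note that $\Lambda_t(A)=0$. We decompose
\[
\Lambda_t(W)=\Phi_t(W)+G_t:V,\qquad\Phi_t=M_t-\eta\,m_t+b\,k_t,
\]
where $G_t=aA-btI-Z_t^*$ and
\[
M_t(W)=U:(Y-Z_t-t^{n-2}W),\qquad k_t(W)=t\tr V-(n-1)(J-\det W).
\]
From now on we write $h=h_t=|t-1|$. For $t\geq1$ we have $G_t=(1-t^{2-p})(aA-bI)-bhI$, with $1-t^{2-p}\leq ph$ and $|aA-bI|\leq C/p^2$. Hence
\begin{equation}\label{eq:G}
G_t=0\quad\text{for }t<1,\qquad\qquad|G_t|\leq Ch/p\quad\text{for }t\geq1.
\end{equation}

At $W=tI$ the functions above are expressed through
\[
N_1(t)=J-t^{n-1}S+(n-1)t^n,\qquad N_2(t)=(n-1)J-tT+t^n.
\]
Namely, $m_t(tI)=2N_1(t)$, $k_t(tI)=-N_2(t)$ and
\begin{equation}\label{eq:MtI}
M_t(tI)=\begin{cases}
t^{n-2}\bigl[nJ-tT+(n-2-(n-1)t)(S-nt)\bigr]&\text{if }t<1,\\
N_1(t)+N_2(t)&\text{if }t\geq1.
\end{cases}
\end{equation}
In particular,
\[
\cI(A,W^0)=\int_0^1t^{p-n-1}\bigl[M_t(tI)+a(nJ-t^{n-1}S)-(n-1)b(J-t^n)-2\eta N_1(t)\bigr]\dd t.
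\]
Integrating the powers of $t$ and collecting the coefficients of $J$, $S$ and $T$, we find
\[
(p-1)\,\cI(A,W^0)=(1-2\eta)N_1(1)+N_2(1)+2(n-1)(1-\eta)\Bigl(\frac J{p-n}-\frac1p\Bigr).
\]
By \eqref{eq:SJT}, $N_1(1)=\delta+O(\rho\delta)$ and $N_2(1)=2\delta+O(\rho\delta)$. Therefore
\begin{equation}\label{eq:value}
\cI(A,W^0)=\beta(\eps-\rho)+\frac{3-2\eta}p\,\delta+O\Bigl(\frac\delta{p^2}\Bigr),\qquad\eps=\frac np,\quad\beta=\frac{2(n-1)(1-\eta)}{(p-1)(p-n)}.
\end{equation}

\medskip\noindent\textbf{Step 3: the estimate at one level.}
Put $w_t=W_t-tI$ if $t$ is active, and $w_t=0$ otherwise. Put $\chi_t=1$ if $t<1$ is inactive or $t>1$ is active, and $\chi_t=0$ otherwise. Let $r_t=(|w_t|+\chi_th)/t$. We claim that, for a.e.\ $t$,
\begin{equation}\label{eq:level}
e_t\geq c\bigl(t^nr_t^2+t^{n-1}\rho\,\chi_th\bigr)-C\delta\bigl(\rho\,\mathbf 1_{\{t<1\}}+\chi_t\bigr).
\end{equation}

Consider first any active $t\leq2$, and drop the subscript from $W_t$ and $w_t$. The equality $|W|=\sqrt n\,t$ gives
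\[
\tr w=-\frac{|w|^2}{2t},\qquad|w|\leq2\sqrt n\,t.
\]
Consequently
\[
\cof W=t^{n-1}I-t^{n-2}w^T+O(t^{n-3}|w|^2),\qquad\det W=t^n+O(t^{n-2}|w|^2).
\]
The remaining linear term in $m_t(W)-m_t(tI)$ is $t^{n-2}A:(w^T-w)$, which vanishes because $A$ is symmetric. Thus
\[
|m_t(W)-m_t(tI)|+|k_t(W)-k_t(tI)|\leq Ct^{n-3}|w|^2.
\]
Since $|W|=|tI|$, we also have $M_t(W)-M_t(tI)=-w:(Y-Z_t+t^{n-2}A)$. By \eqref{eq:Y}, the matrix in parentheses equals $x_tI+X_t$, where
\begin{align*}
x_t&=t^{n-2}\bigl(2-\rho+(n-2)h\bigr),&X_t&=t^{n-2}P&&\text{for }t<1,\\
x_t&=1-\rho+t^{n-2},&X_t&=P+(t^{n-2}-1)\mu&&\text{for }t\geq1.
\end{align*}
In both cases $x_t\geq t^{n-2}$, so
\[
M_t(W)-M_t(tI)\geq\tfrac12t^{n-3}|w|^2-|X_t||w|.
\]
For small $\eta$ and large $p$, Young's inequality now yields
\begin{equation}\label{eq:coercive}
\Phi_t(W)-\Phi_t(tI)\geq\tfrac14t^{n-3}|w|^2-C\rho\delta-C\rho^2h^2\,\mathbf 1_{\{t>1\}}.
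\end{equation}

If $t>1$ is inactive, both sides of \eqref{eq:level} vanish. Four cases remain.

\smallskip\emph{Case 1: $t<1$ is active.} Here $G_t=0$, and \eqref{eq:level} follows from \eqref{eq:coercive}.

\smallskip\emph{Case 2: $t<1$ is inactive.} Admissibility gives $t\geq|A|/\sqrt n\geq S/n$, that is, $h\leq\rho/n$. By \eqref{eq:SJT} and \eqref{eq:MtI},
\[
M_t(tI)=-(n-1)t^{n-2}h(2\rho-nh)+O(\delta),\qquad|N_1(t)|+|N_2(t)|\leq C(\rho h+\delta).
\]
Since $n-1\geq2$, for small $\eta$ and large $p$ we get $e_t=-\Phi_t(tI)\geq\rho h-C\delta$. As $h^2\leq\rho h$, this gives \eqref{eq:level}.

\smallskip\emph{Case 3: $1<t\leq2$ is active.} By \eqref{eq:SJT},
\begin{align*}
N_1(t)&=\bigl[1-nt^{n-1}+(n-1)t^n\bigr]+\rho(t^{n-1}-1)+O(\delta),\\
N_2(t)&=\bigl[n-1-nt+t^n\bigr]+(n-1)\rho h+O(\delta).
\end{align*}
Each bracket vanishes to second order at $t=1$ and has second derivative at least $n(n-1)$ for $t\geq1$. Hence
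\[
\Phi_t(tI)=(1-2\eta)N_1(t)+(1-b)N_2(t)\geq h^2+\rho h-C\delta.
\]
Since $|V|\leq C(\rho+h+|w|)$, \eqref{eq:G} gives $|G_t:V|\leq\frac Cp(\rho h+h^2+|w|^2)$. Together with \eqref{eq:coercive}, this shows that
\[
e_t\geq c\bigl(|w|^2+h^2+\rho h\bigr)-C\delta,
\]
which is \eqref{eq:level}.

\smallskip\emph{Case 4: $t>2$ is active.} By the Cauchy--Schwarz inequality,
\[
M_t(W)=nJ+nt^n-W:(Y+t^{n-2}A)\geq n(t-1)(t^{n-1}-1)-C\rho t^n\geq\bigl(\tfrac98-C\rho\bigr)t^n.
\]
The other terms of $\Lambda_t(W)$ are $O((\eta+1/p)t^n)$. So $e_t\geq t^n$, and \eqref{eq:level} holds because $r_t\leq C$.

\medskip\noindent\textbf{Step 4: the interaction between levels.}
Observe that $\chi_t=1$ implies $t\geq\frac12$, by Case 2. In Case 1 we have $u_t=-w_t$, and in the other cases $|u_t|\leq\rho+\sqrt n\,h+|w_t|$. Both $W_t$ and $W_t^0$ have norm at most $\sqrt n\,t$, so $|v_t|\leq Ct^{n-2}|u_t|$. Thus \eqref{eq:BQ} applies with $g=r+\rho\chi$.

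Next,
\[
\cQ(\chi)\leq4\int_0^\infty t^{p-2}\chi_th_t\dd t.
\]
Indeed, on the part of $\{t<s\}$ where $h_s\leq h_t$ we integrate first in $s$, over a set of measure at most $2h_t$. On the rest we use $t^{p-2}\leq s^{p-2}$ and integrate first in $t$. With \eqref{eq:hardy} and $\rho\leq C/p$, we obtain
\[
|\cB(u,v)|\leq C\cQ(r)+C\rho^2\cQ(\chi)\leq\frac Cp\int_0^\infty\bigl(t^{p-1}r_t^2+t^{p-2}\rho\,\chi_th_t\bigr)\dd t.
\]
For large $p$ this is absorbed by the positive terms of \eqref{eq:level}. Then \eqref{eq:expand} gives
\[
\cI(A,W)-\cI(A,W^0)\geq\int_0^\infty t^{p-2}\chi_t\,(c\rho h_t-C\delta)\dd t-\frac{C\rho\delta}{p}.
\]
The integrand is negative only where $h_t\leq C\delta/\rho\leq C/p^2$, and there $t^{p-2}\leq C$. We conclude that
\begin{equation}\label{eq:loss}
\cI(A,W)\geq\cI(A,W^0)-\frac{C\delta}{p^2}.
\end{equation}

\medskip\noindent\textbf{Step 5: comparison of the cubic terms.}
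This is where we need $\eta>0$. We have
\[
3<3+\eta<\frac{3-2\eta}{1-\eta}.
\]
Put $\gamma=\frac{(3+\eta)n}{2(n-1)}$. For large $p$, the first inequality and \eqref{eq:kappa} give $0\leq\rho(\rho-\kappa)\leq\gamma\delta$. The second, with \eqref{eq:value} and \eqref{eq:loss}, gives $\cI(A,W)\geq\beta(\eps-\rho+\gamma\delta/\eps)$. Since $\rho\geq\kappa$,
\[
\cI(A,W)\geq\beta\Bigl(\eps-\rho+\frac{\kappa(\rho-\kappa)}\eps\Bigr)=\beta(\eps-\kappa)\Bigl(1-\frac{\rho-\kappa}\eps\Bigr).
\]
By hypothesis $\eps-\kappa=1/\cK(A)-(p-n)/p\geq0$. Also $\rho-\kappa\leq C\rho^2\leq\eps/2$, $\beta\geq2/p^2$ and $|A|\leq\sqrt n$. This proves (i).

\medskip\noindent\textbf{Step 6: arbitrary matrices.}
By scaling, it suffices to show that $\cI(A,W)\geq-C^p$ when $|A|\leq1$. If $t\geq1$ is active, then $|\det W_t|\leq t^n$ and
\[
\ell_t(W_t)=(1-\eta)nt^n+\bigl((n-1)b-(n-2)\eta\bigr)\det W_t+O(t^{n-1}).
\]
Since $\eta\leq\frac14$, there is $t_0=t_0(n)\geq1$ such that, for large $p$, $\ell_t(W_t)\geq t^n$ at all active $t\geq t_0$. Let $\theta$ be the indicator function of these levels. For $t<t_0$ the quantities $\ell_t(W_t)$, $U_t$ and $V_t$ are $O(1)$. Hence \eqref{eq:BQ} applies to $U,V$ with $g_t=\theta_t+t^{1-n}\mathbf 1_{\{t<t_0\}}$. By \eqref{eq:hardy} and $p\geq2n$,
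\[
\cI(A,W)\geq\Bigl(1-\frac Cp\Bigr)\int_0^\infty t^{p-1}\theta_t\dd t-Ct_0^p\geq-Ct_0^p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $t>0$ let $\varphi_t$ be the projection of $\varphi$ given by Lemma~\ref{lem:projection} below, with $L=\sqrt n\,t$. If $\Pi$ denotes the projection for $t=1$, then $\varphi_t=t\,\Pi(\varphi/t)$, so $t\mapsto\varphi_t$ is continuous in $L^2$. Taking limits of mollifications, we may choose $W_t(x)=\D\varphi_t(x)$ jointly measurable. We have $\varphi_t=\varphi$ once $\sqrt n\,t\geq\|\D\varphi\|_\infty$. By Lemma~\ref{lem:projection} and Fubini's theorem, $W(x)$ is admissible for $A(x)=\D\varphi(x)$ at a.e.\ $x$.

For periodic Lipschitz maps $\xi,\xi'$ the rows of $\cof\D\xi'$ are divergence free, and so
\[
\int_Q\D\xi:\cof\D\xi'\dd x=0.
\]
Therefore $U_t:Y$, $A:V_t$, $J$, $\det W_t$ and $U_t:V_s$ all have integral zero over $Q$. What is left is
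\[
\int_Q\cI(A,W)\dd x=-(1-\eta)\int_0^\infty t^{p-3}\int_Q\D\varphi_t:(\D\varphi-\D\varphi_t)\dd x\dd t\leq0,
\]
by \eqref{eq:sign}. Choose $K'$ with $K<K'<p/(p-n)$. Using Lemma~\ref{lem:pointwise}(i) where $A\in\cC_{K'}\setminus\{0\}$, and (ii) elsewhere, we get
\[
\int_{\{\D\varphi\in\cC_{K'}\}}|\D\varphi|^p\dd x\leq C(n,p,K')\int_{\{\D\varphi\notin\cC_{K'}\}}|\D\varphi|^p\dd x.
\]
The set $\cC_K\cap\{|A|=1\}$ is compact and lies in the interior of $\cC_{K'}$. Hence
\[
|A|\leq C(n,K,K')\dist(A,\cC_K)\qquad\text{for }A\notin\cC_{K'}.
\]
The theorem follows, and the constants are locally bounded in $(p,K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
From \eqref{eq:K} and the Cauchy--Schwarz inequality we have $K_O\leq\cK^{n-1}$. By \cite{Reshetnyak}, or by \cite[Theorem~1.1]{HBL}, quasiregular maps with outer dilatation close enough to $1$ belong to $W^{1,p_n}_{\mathrm{loc}}$. Choose $K_n>1$ so that this applies to $f$ and so that $p_n<nK_n/(K_n-1)$.

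Fix $q$ with $p_n<q<nK/(K-1)$, and suppose that $f\in W^{1,p}_{\mathrm{loc}}$ for some $p\in[p_n,q]$. By scaling and density, Theorem~\ref{thm:main} holds for compactly supported maps in $W^{1,p}(\R^n;\R^n)$. Let $B$ be a ball with $2B\Subset\Omega$, let $\zeta\geq0$ be a standard cutoff between $B$ and $2B$, and let $f_{2B}$ be the mean of $f$ on $2B$. Since $\cC_K$ is a cone, $\varphi=\zeta(f-f_{2B})$ satisfies
\[
\dist(\D\varphi,\cC_K)\leq|\nabla\zeta|\,|f-f_{2B}|.
\]
Theorem~\ref{thm:main} and the Sobolev--Poincar\'e inequality give
\[
\Bigl(\frac1{|B|}\int_B|\D f|^p\dd x\Bigr)^{1/p}\leq C\Bigl(\frac1{|2B|}\int_{2B}|\D f|^n\dd x\Bigr)^{1/n},
\]
with $C$ independent of $B$ and of $p\in[p_n,q]$. By Fatou's lemma, the set of $p\in[p_n,q]$ with $f\in W^{1,p}_{\mathrm{loc}}$ is closed. By Gehring's lemma \cite[Chapter~14]{IM01}, a reverse H\"older inequality of this form implies local integrability to some power above $p$, so the set is also relatively open. It contains $p_n$, hence it contains $q$. This proves \eqref{eq:exponent}.

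A continuous map in $W^{1,p}_{\mathrm{loc}}$, with $p>n$, satisfies
\[
\dim f(E)\leq\frac{p\dim E}{p-n+\dim E},
\]
see \cite{GV,Kaufman}. Letting $p\uparrow nK/(K-1)$ gives the first inequality in \eqref{eq:dimension}. The inverse of $f$ is quasiconformal, and $\D f^{-1}\in\cC_K$ a.e.\ because $\cK(A^{-1})=\cK(A)$. The same argument applied to $f^{-1}$ gives the second inequality. The statement about linear dilatation follows from \eqref{eq:compare}.
\end{proof}

It remains to justify the properties of the projection. The next lemma is a case of \cite[Lemma~2.2]{HBL}, which extends \cite[Lemma~4]{AAB} to vector-valued maps. We reproduce the argument so that the paper can be read on its own.

\begin{lemma}\label{lem:projection}
Let $\varphi\in C^\infty_{\mathrm{per}}(Q;\R^n)$ and $L>0$. Let $\psi$ be the $L^2(Q)$-projection of $\varphi$ onto
\[
\mathcal A=\{\xi\in W^{1,\infty}_{\mathrm{per}}(Q;\R^n):|\D\xi|\leq L\text{ a.e.}\}.
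\]
Then $\D\psi=\D\varphi$ a.e.\ on $\{|\D\psi|<L\}$, and
\begin{equation}\label{eq:sign}
\int_Q\D\psi:(\D\varphi-\D\psi)\dd x\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Since $\mathcal A$ is closed and convex, $\psi$ exists, and the Lipschitz map $z=\varphi-\psi$ satisfies
\begin{equation}\label{eq:VI}
\int_Qz\cdot(\xi-\psi)\dd x\leq0\qquad\text{for all }\xi\in\mathcal A.
\end{equation}
For $y\in\R^n$ put
\[
\Gamma(y)=\int_Q\bigl(z(\cdot+y)-z\bigr)\cdot\bigl(\psi(\cdot+y)-\psi\bigr)\dd x=\int_Qz\cdot\bigl(2\psi-\psi(\cdot+y)-\psi(\cdot-y)\bigr)\dd x.
\]
Translates of $\psi$ lie in $\mathcal A$, so $\Gamma\geq0$. Dividing by $|y|^2$, letting $y\to0$ along each coordinate axis and summing gives \eqref{eq:sign}.

For small $s>0$ let $\nu_s$ be the normalized indicator function of the ball $B_s(0)$. Let $\omega_s$ be a standard mollifier supported in that ball, so that $|\nabla\omega_s|\leq C\nu_s/s$. Put $d=L-|\D\psi|$ and
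\[
\xi_s=\nu_s*\psi+\alpha s\,\omega_s*(dz).
\]
Then $|\D\xi_s|\leq L-(1-C\alpha\|z\|_\infty)\,\nu_s*d$. Thus $\xi_s\in\mathcal A$ for a small $\alpha>0$ independent of $s$. By \eqref{eq:VI},
\[
\alpha s\int_Qz\cdot\omega_s*(dz)\dd x\leq\int_Qz\cdot(\psi-\nu_s*\psi)\dd x=\frac12\int\nu_s(y)\,\Gamma(y)\dd y=O(s^2).
\]
Dividing by $s$ and letting $s\to0$, we find $\int_Qd\,|z|^2\dd x=0$. So $z=0$, and hence $\D z=0$, a.e.\ on $\{d>0\}$.
\end{proof}

\end{document}
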